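\documentclass[11pt]{article}
\usepackage[a4paper,margin=26mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem*{ktheorem}{Theorem (Keller)}
\newtheorem*{cstheorem}{Theorem (Clarkson--Shor)}
\newcommand{\HD}{\operatorname{HD}}
\newcommand{\depth}{\operatorname{depth}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\K}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\N}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\title{A Wider Range of Exact Hadwiger--Debrunner Numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
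\maketitle
\vspace{-1.7em}
\begin{abstract}
Keller recently proved that the Hadwiger--Debrunner number $\HD_d(p,q)$
equals $p-q+1$ for $q\ge p^{1-1/\rho_d+\eta}$ and large $p$, where
$\rho_d\approx d-1/2$ is Rubin's exponent for weak $\eps$-nets.
For every $d\ge3$, we replace $\rho_d$ by
$\alpha_d=\lfloor(3d+2)/4\rfloor$. In $\RR^3$, the range becomes
$q\ge p^{1/2+\eta}$. The main step is a construction of weak $\eps$-nets
of size $O(\eps^{-\alpha_d-\sigma})$ for every $\sigma>0$.

We also show that in the plane the equality fails for all
$3\le q\le c(\log p/\log\log p)^2$, which rules out the proposed range
$q\ge C\log p$. For this we improve the planar lower bound of Bukh,
Matou\v{s}ek, and Nivasch for weak $\eps$-nets.
\end{abstract}

\section{Introduction}

\subsection{Background}

A family of at least $p$ sets has the \emph{$(p,q)$-property} if every
$p$ of its members include $q$ that share a point. For $p\ge q\ge d+1$,
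the \emph{Hadwiger--Debrunner number} $\HD_d(p,q)$ is the least number of
points that suffices to pierce every finite family of nonempty compact
convex sets in $\RR^d$ with this property. Its finiteness is the
$(p,q)$-theorem of Alon and Kleitman \cite{AK92}.
One always has $\HD_d(p,q)\ge p-q+1$, and Hadwiger and Debrunner
\cite{HD57} showed that equality holds for $q>(d-1)p/d+1$.
We study how small $q$ can be while equality persists.

\paragraph{Weak $\eps$-nets.}
A \emph{weak $\eps$-net} for a finite multiset $P$ in $\RR^d$ is a set that
meets every convex set containing at least $\eps|P|$ points of $P$.
Let $f_d(\eps)$ be the least number such that every $P$ has a weak
$\eps$-net of at most this size. Alon, B\'ar\'any, F\"uredi, and Kleitman
\cite{ABFK92} proved that it is finite, and Chazelle et al.\
\cite{CEGG95} obtained $f_d(\eps)=\widetilde O(\eps^{-d})$.
The best previous upper bounds are due to Rubin
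\cite{RubinPlane,RubinHigher}. They have the form
$O(\eps^{-\rho_d-\sigma})$ for every $\sigma>0$, with
\[
 \rho_2=\tfrac32,\qquad \rho_3=2.558,\qquad \rho_4=3.48,\qquad
 \rho_d=\tfrac12\bigl(d+\sqrt{d^2-2d}\bigr)\quad(d\ge5).
\]
For $d\ge3$, Bhore, Browne, and Zheng \cite{BBZ26} recently gave a lower
bound $\Omega(\eps^{-\gamma_d})$, where $\gamma_3=3/2$ and
$\gamma_d=\sqrt{d/2}+O(1)$. In the plane, the best previous lower bound is
$\Omega(\eps^{-1}\log(1/\eps))$, due to Bukh, Matou\v{s}ek, and Nivasch
\cite{BMN11}.

\paragraph{The exact range.}
Keller, Smorodinsky, and Tardos \cite{KST18} proved that
$\HD_d(p,q)\le p-q+2$ for $q\ge p^{1-1/d+\eta}$ and large $p$.
Keller \cite{Keller26} removed the extra point and obtained the exact value
for $q\ge p^{1-1/\rho_d+\eta}$. She also showed that the exponent of the
exact range is determined by the weak-net exponent.

\begin{ktheorem}[\cite{Keller26}, Theorem 2]
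Fix $d\ge2$ and $s\ge1$. The bound $f_d(\eps)=O(\eps^{-s-\sigma})$ holds
for every $\sigma>0$ if and only if, for every $\eta>0$ and all
sufficiently large $p$, one has $\HD_d(p,q)=p-q+1$ whenever
$p\ge q\ge d+1$ and $q\ge p^{1-1/s+\eta}$.
\end{ktheorem}

A polynomially wider range therefore requires smaller nets than Rubin's.

\subsection{Our results}

Put $\alpha_d=\lfloor(3d+2)/4\rfloor$. Our main result widens the exact
range in every dimension $d\ge3$.

\begin{theorem}\label{thm:main}
Let $d\ge3$ and $\eta>0$. If $p$ is sufficiently large in terms of $d$ and
$\eta$, then
\[
 p\ge q\ge p^{1-1/\alpha_d+\eta},\quad q\ge d+1
 \qquad\Longrightarrow\qquad
 \boxed{\HD_d(p,q)=p-q+1.}
\]
\end{theorem}

The table compares the exponents of the two ranges.
\[
\begin{array}{l|cccccc}
 d&3&4&5&6&7&d\to\infty\\ \hline
 1-1/\rho_d\ \ \text{\cite{Keller26}}
 &0.609&0.713&0.775&0.816&0.845&1-\frac1d+O(d^{-2})\\[2pt]
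 1-1/\alpha_d
 &1/2&2/3&3/4&4/5&4/5&1-\frac4{3d}+O(d^{-2})
\end{array}
\]
We deduce Theorem~\ref{thm:main} from a new bound on weak nets.

\begin{theorem}\label{thm:nets}
For every $d\ge3$ and $\sigma>0$,
\[
 f_d(\eps)=O_{d,\sigma}\bigl(\eps^{-\alpha_d-\sigma}\bigr).
\]
In particular, $f_3(\eps)=O_\sigma(\eps^{-2-\sigma})$.
\end{theorem}

To our knowledge, this is the first bound whose exponent is below $cd$, for
a constant $c<1$ and all large $d$. Substituting it into
\cite[Section~2.1]{KST18} also gives
$\HD_d(p,q)\le p^{\alpha_d(q-1)/(q-d)+o(1)}$ for fixed $q>d\ge3$, in place
of the same bound with $\rho_d$.

The proof uses no recursion in $\eps$. By linear programming duality, as in
\cite{AK92}, it suffices to find one point that has large expected Tukey
depth in a random $\eps$-fraction of $P$. We find it by applying Helly's
theorem inside a flat selected by $\alpha_d$ points of $P$. The flats come
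from repeated slicing by coordinate hyperplanes, an idea that goes back to
\cite{ABFK92,CEGG95}; reductions to vertical lines are also central in
\cite{RubinHigher}. The Helly step is the familiar lexicographic proof of
the fractional Helly theorem \cite[Section~8.1]{Mat02}.

\paragraph{The widest range for the exact bound.}
In the plane, Keller \cite{Keller26} proposed $q\ge C\log p$ as a natural
candidate for the full exact range. We show that the equality does not
extend that far.

\begin{theorem}\label{thm:plane}
As $\eps\to0$,
\[
 f_2(\eps)=\Omega\left(\frac1\eps
 \Bigl(\frac{\log(1/\eps)}{\log\log(1/\eps)}\Bigr)^2\right).
\]
Consequently, there is $c>0$ such that $\HD_2(p,q)>p$ whenever $p$ is
sufficiently large and $3\le q\le c(\log p/\log\log p)^2$.
\end{theorem}

We do not determine the optimal range. In the plane, the best sufficient
condition remains $q\ge p^{1/3+\eta}$ \cite{Keller26}. For $d\ge3$, the
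optimal exponent now lies between $1-1/\gamma_d$ and $1-1/\alpha_d$.
In $\RR^3$, it lies between $1/3$ and $1/2$.

\paragraph{Organization.}
Section~\ref{sec:upper} contains the proofs of Theorems~\ref{thm:main}
and~\ref{thm:nets}. The planar construction is given in
Section~\ref{sec:plane}.

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:nets}}
\label{sec:upper}

Fix $d\ge3$, and write
\[
 j=\alpha_d,\qquad i=d+1-j,\qquad h=\lfloor d/2\rfloor.
\]
Since $j=\lceil(d+h)/2\rceil$, we have
\begin{equation}\label{eq:parameters}
 2\le i\le d-1,\qquad j-h\ge i-1.
\end{equation}
Throughout this section, $\eps$ is a sufficiently small power of $1/2$ and
$L=3d^2\log_2(1/\eps)$. The set $P\subset\RR^d$ consists of $n$ points in
general position, with $n$ divisible by $2^L$, and $\mu$ is the uniform
probability measure on $P$. Let $\K$ be the family of all subsets of $P$ of
size $\eps n$. Tuples are ordered and may have repeated entries. We write
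$X\gtrsim Y$ if $X\ge Y/L^C$, where $C$ depends only on $d$ and on the
constant $\omega$ introduced in Proposition~\ref{prop:deep}.

The plan is as follows. A $j$-tuple lies in a random member of $\K$ with
average probability $\eps^j$. Section~\ref{sec:flats} shows that such a
tuple can select a flat of dimension $d-j=i-1$. Within this flat, Helly's
theorem turns intersections of $i$ sets into a point common to many sets.
This point may have small depth, but then the tuples that select it are
rare, and so each of them lies in more sets. The second inequality in
(\ref{eq:parameters}) ensures that this gain pays for the loss of depth.

\subsection{Depth and shallow tuples}

For a finite nonempty set $K$, let $\depth(z,K)$ be the minimum of
$|K\cap H|/|K|$ over closed halfspaces $H$ containing $z$. For
$0<\delta\le1$, put $D_\delta(K)=\{z:\depth(z,K)\ge\delta\}$. By the
separation theorem,
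\begin{equation}\label{eq:region}
 D_\delta(K)=\bigcap\bigl\{\conv K':K'\subseteq K,\
 |K\setminus K'|<\delta|K|\bigr\}.
\end{equation}
In particular, $D_\delta(K)$ is compact and convex.

Call a tuple of points of $K$ \emph{$\delta$-shallow in $K$} if it lies in
a closed halfspace that contains at most $\delta|K|$ points of $K$. We
count such tuples using the following case of the bound on $(\le k)$-sets.

\begin{cstheorem}[\cite{CS89}]
A nonempty finite set $R$ in general position in $\RR^d$ has
$O_{d,k}(|R|^{\lfloor d/2\rfloor})$ subsets of size at most $k$ that are of
the form $R\cap H$ for a halfspace $H$.
\end{cstheorem}

\begin{lemma}\label{lem:shallow}
For $K\subseteq P$ and $0<\delta\le1$, the fraction of tuples in $K^j$ that
are $\delta$-shallow in $K$ is $O_d(\delta^{i-1})$.
\end{lemma}
\begin{proof}
Put $k=\delta|K|$. If $k<1$, there are no such tuples. Otherwise, form $R$
by retaining each point of $K$ independently with probability $1/(2k)$.
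Suppose that $S\subseteq K$ has at most $j$ points and lies in a halfspace
$H$ with $|K\cap H|\le k$. Then $R\cap H=S$ with probability at least
\[
 (2k)^{-j}\bigl(1-1/(2k)\bigr)^k\ge\tfrac12(2k)^{-j}.
\]
Since $\EE|R|^h=O_d(\delta^{-h})$, the Clarkson--Shor theorem bounds the
number of such sets $S$ by $O_d(k^j\delta^{-h})=O_d(\delta^{j-h}|K|^j)$.
Each is the set of entries of $O_d(1)$ tuples. Now use
(\ref{eq:parameters}).
\end{proof}

\subsection{Selecting a flat with $j$ points}\label{sec:flats}

The lists in the next lemma are fixed before the set $B$ is given.

\begin{lemma}\label{lem:lists}
There are a number $\kappa=L^{-O_d(1)}$ and, for each $\bx\in P^j$, a list
$\LL(\bx)$ of $O_d(L^j)$ flats of dimension $d-j$, with the following
property. For every $B\subseteq P$ with $\mu(B)\ge\eps^{2d}$, some flat
meets $D_\kappa(B)$ and belongs to $\LL(\bx)$ for at least a
$\kappa$-fraction of the tuples $\bx\in B^j$.
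\end{lemma}
\begin{proof}
For $c\in\RR^k$, let $\Phi_c$ be the flat of points of $\RR^d$ whose first
$k$ coordinates are given by $c$.

\emph{The lists.} By recursion on $k\le j$, we designate certain tuples in
$P^{k+1}$ as \emph{$c$-simplices}, for $c\in\RR^k$. The convex hull of a
$c$-simplex will always meet $\Phi_c$. For $k=0$ there is only one $c$, and
every point of $P$ is a $c$-simplex.

Let $k<j$ and $c\in\RR^k$. For each $c$-simplex $\by$, fix a point of
$\conv\by\cap\Phi_c$, and call its $(k+1)$st coordinate the \emph{height}
of $\by$. Sort the $c$-simplices by height, breaking ties arbitrarily.
Build a binary tree $\mathcal T_c$ by repeatedly halving this sequence as
evenly as possible, stopping at singletons or after $L$ levels. Each leaf
contains at most $2^{-L}n^{k+1}$ tuples. For every inner node $v$, fix a
number $s_v$ that weakly separates the heights in its two children.
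For $\by\in P^{k+1}$, define
\[
 \LL_{k+1}(\by)=\bigl\{(c,s_v):\by\text{ is a $c$-simplex and $v$ is an
 inner node of $\mathcal T_c$ containing }\by\bigr\}.
\]
For $c'\in\RR^{k+1}$, a tuple in $P^{k+2}$ is a $c'$-simplex if its convex
hull meets $\Phi_{c'}$ and some $k+1$ of its entries, in some order, form a
tuple $\by$ with $c'\in\LL_{k+1}(\by)$.

We have $|\LL_1(\by)|\le L$. For $k\ge1$, a tuple is a $c$-simplex for at
most $(k+1)!\max|\LL_k|$ points $c\in\RR^k$, so
$\max|\LL_{k+1}|\le(k+1)!\,L\max|\LL_k|$. Thus the lists
$\LL(\bx)=\{\Phi_c:c\in\LL_j(\bx)\}$ have the required size.

\emph{A popular point.} Fix $B$. We claim that for every $k\le j$ there is
$c\in\RR^k$ such that the fraction $g$ of $c$-simplices in $B^{k+1}$
satisfies $g\gtrsim1$. This is clear for $k=0$. Suppose it holds for some
$k<j$, and put $\beta=\frac12g^{2^{k+1}}\gtrsim1$.

Choose $\by,\by'\in B^{k+1}$ independently and uniformly. Their \emph{box}
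consists of the $2^{k+1}$ tuples obtained by taking each entry from the
corresponding position of $\by$ or of $\by'$. By $k+1$ applications of the
Cauchy--Schwarz inequality, the box consists entirely of $c$-simplices with
probability at least $2\beta$. In this event, let $v$ be the smallest node
of $\mathcal T_c$ containing the box.

Call a node \emph{heavy} if it contains at least a $\beta$-fraction of
$B^{k+1}$, and \emph{light} otherwise. Leaves are light, because
\[
 2^{-L}\mu(B)^{-(k+1)}\le\eps^{3d^2-2d^2}<\beta.
\]
Hence there are at most $L/\beta$ heavy nodes. If $v$ is light, then $\by'$
lies in the largest light node containing $\by$, which has probability at
most $\beta$. It follows that one fixed heavy node occurs as $v$ with
probability at least $\beta^2/L$.

When this happens, the box meets both children of $v$. Any two tuples of
the box are joined by a sequence of changes of one entry, so the box
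contains two tuples that differ in one position and lie in different
children. Together they use $k+2$ of the $2k+2$ sampled points. Their
heights lie weakly on opposite sides of $s_v$, so the convex hull of these
points meets $\Phi_{(c,s_v)}$. Also, $(c,s_v)$ is in the list of either
tuple. The $k+2$ points therefore form a $(c,s_v)$-simplex. There are at
most $4^{k+1}$ ways to choose their positions in the sample, so such
simplices form at least a $\beta^2/(4^{k+1}L)$ fraction of $B^{k+2}$.
This proves the claim.

\emph{Depth.} Take $c$ and $g$ from the claim with $k=j$. At least a
$g/(j+1)!$ fraction of the tuples $\bx\in B^j$ satisfy $\Phi_c\in\LL(\bx)$.
Choose $\kappa=L^{-C}$, with $C=C(d)$ so large that
$\kappa\le g/((d+1)(j+1)!)$ for every admissible $B$. Consider any $d+1$
subsets of $B$, each omitting fewer than $\kappa|B|$ points. Less than a
$g$-fraction of $B^{j+1}$ uses an omitted point, so some $c$-simplex lies
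in all these subsets. Their convex hulls thus have a common point in
$\Phi_c$. Helly's theorem and (\ref{eq:region}) now show that $\Phi_c$
meets $D_\kappa(B)$.
\end{proof}

\subsection{A point of large expected depth}

\begin{proposition}\label{prop:deep}
Let $0<\omega\le1/2$, and let $\eps$ be sufficiently small in terms of $d$
and $\omega$. For every probability distribution on $\K$, there is
$z\in\RR^d$ with
\[
 \EE_K\depth(z,K)\ge\eps^{j+5d^2\omega}.
\]
\end{proposition}
\begin{proof}
Put $M=\max_z\EE_K\depth(z,K)$. Choose $K_1,\ldots,K_i$ from the given
distribution and $\bx$ uniformly from $P^j$, all independently. Write
\[
 A=K_1\cap\cdots\cap K_i,\qquad F(\bx)=\Pr_K[\bx\in K^j].
\]
Since $\EE F=\eps^j$, Jensen's inequality gives
\begin{equation}\label{eq:T}
 T:=\Pr[\bx\in A^j]=\EE\,\mu(A)^j=\EE F^i\ge\eps^{ij}.
\end{equation}

\emph{Step 1: choosing a scale.}
The choices with $\mu(A)<\eps^{i+1}$ contribute at most $T/2$ to
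$\EE\,\mu(A)^j$. Fix $K_1,\ldots,K_i$ with $\mu(A)\ge\eps^{i+1}$.
For an index $\ell$ and a closed halfspace $H$ meeting $A$, let
$\delta(\ell,H)=|K_\ell\cap H|/|K_\ell|$. Choose $\ell$ and $H$ to maximize
\[
 \mu(A\cap H)\big/\delta(\ell,H)^\omega,
\]
and put $B=A\cap H$ and $\delta=\delta(\ell,H)$. Comparison with a
halfspace containing $P$ gives $\mu(B)\ge\mu(A)\delta^\omega$. Also
$\mu(B)\le\eps\delta$. Hence $\delta^{1-\omega}\ge\eps^i$, and
\begin{equation}\label{eq:B}
 \delta\ge\eps^{2d},\qquad
 \mu(B)\ge\eps^{2d\omega}\mu(A)\ge\eps^{2d}.
\end{equation}
Every tuple in $B^j$ is $\delta$-shallow in $K_\ell$.

Let $\kappa$ be as in Lemma~\ref{lem:lists}. If $z\in D_\kappa(B)$, then
every closed halfspace $H'$ containing $z$ satisfies
$\mu(A\cap H')\ge\kappa\mu(B)$. By maximality,
$\delta(\ell',H')\ge\kappa^{1/\omega}\delta$ for every index $\ell'$. Thus
\begin{equation}\label{eq:transfer}
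 D_\kappa(B)\subseteq D_{\kappa^{1/\omega}\delta}(K_{\ell'})
 \qquad(1\le\ell'\le i).
\end{equation}

By (\ref{eq:B}), there is a power of two $\Delta\le1$ such that the choices
with $\Delta/2<\delta\le\Delta$ contribute at least $T/(2L)$ to
$\EE\,\mu(A)^j$. Put $\Delta'=\kappa^{1/\omega}\Delta/2$, so that
$\Delta'\gtrsim\Delta$. Let $\mathcal E$ be the event that
\begin{enumerate}
\item[(a)] $\bx\in A^j$;
\item[(b)] $\bx$ is $\Delta$-shallow in at least one of $K_1,\ldots,K_i$;
\item[(c)] some flat in $\LL(\bx)$ meets
$D_{\Delta'}(K_1)\cap\cdots\cap D_{\Delta'}(K_i)$.
\end{enumerate}
For each of the choices just selected, Lemma~\ref{lem:lists} and
(\ref{eq:transfer}) show that $\mathcal E$ holds for at least a
$\kappa$-fraction of $B^j$. Writing $\Pr[\mathcal E]=\gamma T$ and using
(\ref{eq:B}), we obtain
\begin{equation}\label{eq:gamma}
 1\ge\gamma\ge\frac{\kappa\,\eps^{2dj\omega}}{2L}
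 \gtrsim\eps^{2d^2\omega}.
\end{equation}

\emph{Step 2: the relevant tuples are rare.}
Let $G(\bx)$ be the probability that $\bx$ belongs to $K^j$ and is
$\Delta$-shallow in $K$. Lemma~\ref{lem:shallow} gives
$\EE G=O_d(\Delta^{i-1}\eps^j)$. Put
\[
 U=\bigl\{\bx\in P^j:G(\bx)\ge\gamma F(\bx)/(2i)\bigr\}.
\]
For $\bx\notin U$, the conditional probability of (a) and (b) is at most
$iG(\bx)F(\bx)^{i-1}\le\gamma F(\bx)^i/2$. Therefore
\begin{equation}\label{eq:lower}
 \Pr[\mathcal E\text{ and }\bx\in U]\ge\gamma T/2.
\end{equation}
On the other hand, $\EE[F\mathbf 1_U]=O_d(\gamma^{-1}\Delta^{i-1}\eps^j)$,
and H\"older's inequality gives
\begin{equation}\label{eq:holder}
 \EE[F^{i-1}\mathbf 1_U]
 \le\bigl(\EE[F\mathbf 1_U]\bigr)^{\frac1{i-1}}
 \bigl(\EE F^i\bigr)^{\frac{i-2}{i-1}}
 =O_d\Bigl(\gamma^{-1}\Delta\,\eps^{\frac j{i-1}}\,
 T^{\frac{i-2}{i-1}}\Bigr).
\end{equation}

\emph{Step 3: Helly's theorem in a flat.}
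Fix $\bx$ and $\Phi\in\LL(\bx)$. Suppose that the $i$ compact convex sets
$C_\ell=\Phi\cap D_{\Delta'}(K_\ell)$ intersect, and let $z$ be the
lexicographically smallest point of their intersection. The points of
$\Phi$ that precede $z$ form a convex set $C_0$, and
$C_0\cap C_1\cap\cdots\cap C_i$ is empty. As $\dim\Phi=i-1$, Helly's
theorem gives $i$ of these sets with empty intersection, and $C_0$ must be
among them. So $z$ is already the lexicographically smallest common point
of some $i-1$ of the sets $C_1,\ldots,C_i$.

There are $i$ choices for the omitted index $\ell$. The other $i-1$ random
sets all contain $\bx$ with probability $F(\bx)^{i-1}$, and they determine
$z$. The set $K_\ell$ is independent of them, so Markov's inequality gives
$z\in D_{\Delta'}(K_\ell)$ with conditional probability at most
$M/\Delta'$. Summing over $\ell$ and $\Phi$, we get
\begin{equation}\label{eq:upper}
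 \Pr[\mathcal E\text{ and }\bx\in U]
 \le O_d(L^j)\,\frac M{\Delta'}\,\EE[F^{i-1}\mathbf 1_U].
\end{equation}

Combine (\ref{eq:lower}), (\ref{eq:holder}), and (\ref{eq:upper}). Since
$\Delta'\gtrsim\Delta$, the scale cancels, and (\ref{eq:T}) and
(\ref{eq:gamma}) yield
\[
 M\gtrsim\gamma^2\bigl(T/\eps^j\bigr)^{1/(i-1)}
 \ge\gamma^2\eps^j\gtrsim\eps^{j+4d^2\omega}.
\]
For small $\eps$, the hidden power of $L$ is at most $\eps^{-d^2\omega}$.
\end{proof}

\subsection{The net and the exact bound}

We use two further results. The $\eps$-net theorem of Haussler and Welzl
\cite{HW87} states that, for a family of VC-dimension at most $v$ and a
finitely supported probability measure, the members of measure at least $t$
can be pierced by $O((v/t)\log(2v/t))$ points of the support. Kupavskii
\cite{Kup20} proved that the polytopes in $\RR^d$ with at most $k$ vertices
have VC-dimension $O(d^2k\log k)$.

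\begin{proof}[Proof of Theorem~\ref{thm:nets}]
We may assume $\sigma<1$. First let $\eps$ and $P$ be as above, and put
$\theta=\eps^{j+\sigma/2}$. Only finitely many vectors
$(\depth(z,K))_{K\in\K}$ occur. By Proposition~\ref{prop:deep}, with
$\omega=\sigma/(10d^2)$, and the minimax theorem, there is a finitely
supported probability measure $\nu$ on $\RR^d$ such that
\[
 \int_0^1\nu\bigl(D_t(K)\bigr)\,dt=\EE_{z\sim\nu}\depth(z,K)\ge\theta
 \qquad\text{for every }K\in\K.
\]
Let $\delta$ range over the $O_d(L)$ powers of two in $(\theta/4,1]$.
The integral is at most $\theta/2+\sum_\delta\delta\,\nu(D_\delta(K))$.
Hence every $K\in\K$ has a scale $\delta$ for which
\begin{equation}\label{eq:scale}
 \nu\bigl(D_\delta(K)\bigr)\ge\frac{c_d\,\theta}{\delta L},
\end{equation}
where $c_d>0$ is a constant.

The $\eps$-net theorem for halfspaces gives a set $Q\subseteq K$ of at most
$k_\delta=O_d(L/\delta)$ points that meets every closed halfspace
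containing at least $\delta|K|$ points of $K$. By separation,
\[
 D_\delta(K)\subseteq\conv Q\subseteq\conv K.
\]
It therefore suffices to pierce, for each $\delta$, all polytopes with at
most $k_\delta$ vertices whose $\nu$-measure is at least the right side of
(\ref{eq:scale}). These polytopes have VC-dimension $O_d(L^2/\delta)$, so
they can be pierced by
\[
 O_d\Bigl(\frac{L^2}\delta\cdot\frac{\delta L}\theta\cdot L\Bigr)
 =O_d(L^4/\theta)
\]
points. The union over all $\delta$ is a weak $\eps$-net of size
$O_d(L^5/\theta)=O_{d,\sigma}(\eps^{-j-\sigma})$.

For arbitrary $\eps$, round down to a power of $1/2$. For an arbitrary
multiset, repeat every point $2^L$ times and perturb the copies into
general position. The resulting nets may be taken inside a fixed ball. As
the perturbation tends to zero, a subsequence of them converges to a set
obeying the same size bound, and this set meets the convex hull of every
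$\eps$-fraction of the original multiset.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:nets}, Keller's theorem applies with $s=\alpha_d$.
\end{proof}

\section{Proof of Theorem~\ref{thm:plane}}\label{sec:plane}

We project a high-dimensional grid to the plane, as Alon \cite{Alon12} did
for strong nets, and bend its lines into parabolas, as Bhore, Browne, and
Zheng \cite{BBZ26} did in dimensions three and above. Lines in different
directions are bent at widely different scales, in the spirit of the
stretched grid of \cite{BMN11}. The gain comes from the fact that a
quadratic form in $D$ variables controls $\binom D2$ such scales
independently.

\subsection{The construction}

Fix $D\ge3$, and put
\[
 m=\binom D2,\qquad \Gamma=\{1,\ldots,4m\}^D,\qquad n=|\Gamma|=(4m)^D.
\]
For $a<b$, a \emph{row of type $ab$} is a subset of $\Gamma$ of the form
\[
 \{x+t(e_a+e_b):t=0,\ldots,2m-1\},\qquad
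 x\in\Gamma,\quad x_a=1,\quad x_b\le2m.
\]
There are $2m(4m)^{D-2}=n/(8m)$ rows of each type, lying on distinct
parallel lines. The total number of rows is $n/8$.

Choose a generic linear map $\varphi=(\varphi_1,\varphi_2):\RR^D\to\RR^2$.
It sends the lines of the rows to distinct nonvertical lines, and different
types receive different slopes. Moreover, three of these lines have
concurrent images only if they are concurrent in $\RR^D$. To see this, note
that concurrence of the images forces a polynomial in the entries of
$\varphi$ to vanish. For three nonconcurrent lines of different types, it
suffices to find one map for which this polynomial is nonzero. If two of
the lines meet, a generic map keeps their common point off the third.
If the lines are pairwise skew, take $y_1$ on the first, and take $y_2$ on
the second outside the plane spanned by $y_1$ and the third. Projecting
along $y_1-y_2$ reduces this case to the previous one.

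For a small $\lambda>0$, let the numbers $w_{ab}$, $a<b$, be
$\lambda,\lambda^2,\ldots,\lambda^m$ in any order. Define
\[
 \psi(x)=\Bigl(\varphi_1(x),\ \varphi_2(x)+\sum_{a<b}w_{ab}x_ax_b\Bigr).
\]
Our point multiset is $\psi(\Gamma)$. The \emph{hull} of a row is the
convex hull of its image under $\psi$.

Along a row of type $ab$, the first coordinate of $\psi$ is a nonconstant
affine function of $t$, and the second is $w_{ab}t^2$ plus an affine
function of $t$. The image of the row thus lies on a parabola. Any point
$z$ of the hull can be written as $\EE\,\psi(x+Y(e_a+e_b))$ for a random
variable $Y\in\{0,\ldots,2m-1\}$. The first coordinate of $z$ determines
$\EE Y$, and the height of $z$ above the parabola is
\begin{equation}\label{eq:height}
 w_{ab}\Var Y.
\end{equation}
Call $z$ \emph{high} for the row if this height is at least $w_{ab}/2$, and
\emph{low} otherwise.

\begin{lemma}\label{lem:high}
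If $\lambda$ is sufficiently small, every point of the plane lies in the
hulls of at most $m$ rows and is high for at most two of them.
\end{lemma}
\begin{proof}
As $\lambda\to0$, the hull of each row converges to a segment of the image
of its line under $\varphi$. There are finitely many rows. So, for small
$\lambda$, hulls can share a point only if their limiting segments do.
Such rows have distinct types, which proves the first assertion.

Suppose that $z$ is high for three rows, with coefficients $w_1<w_2<w_3$.
By the choice of $\varphi$, their lines have a common point $y\in\RR^D$.
All three parabolas pass through $\psi(y)$, and their slopes $s_1,s_2,s_3$
there converge to distinct finite limits as $\lambda\to0$. Write
$z=\psi(y)+(\xi,\zeta)$. With constants independent of $\lambda$, we have
$\xi=O(1)$, and the height of $z$ above the $\ell$th parabola is
\[
 \zeta-s_\ell\xi-O(w_\ell\xi^2).
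\]
By (\ref{eq:height}), this height is $O(w_\ell)$. The cases $\ell=1,2$ give
$\xi,\zeta=O(w_2)$. The height above the third parabola is then
$O(w_2)=O(\lambda w_3)$, which is less than $w_3/2$ for small $\lambda$.
This is a contradiction.
\end{proof}

\subsection{The lower bound and its consequence}

\begin{proof}[Proof of Theorem~\ref{thm:plane}]
Put $\eps_D=m/n$, and let $\N$ be a weak $\eps_D$-net for $\psi(\Gamma)$.
Consider a row for which no point of $\N$ is high. We claim that its hull
contains more than $m$ points of $\N$.

Otherwise, for each point of $\N$ in the hull, delete from the row an
element whose parameter $t$ satisfies $|\EE Y-t|\le1/2$. At least $m$
elements remain, so the convex hull of their images contains a point
$z\in\N$. Represent $z$ by a variable $Y$ supported on the remaining
parameters. If $t$ is the parameter deleted for $z$, then
\[
 \Var Y=\EE(Y-t)^2-(\EE Y-t)^2\ge3/4.
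\]
So $z$ is high, which is a contradiction.

By Lemma~\ref{lem:high}, at most $2|\N|$ rows have a high point of $\N$,
and there are at most $m|\N|$ incidences between $\N$ and the hulls. By the
claim, at most $|\N|$ rows have no high point. Hence $n/8\le3|\N|$, that is,
\[
 |\N|\ge\frac m{24\,\eps_D}.
\]

Given a small $\eps$, take the largest $D$ with $\eps_D\ge\eps$. Since
$\log(1/\eps_D)=\Theta(D\log D)$, we have
$D=\Theta(\log(1/\eps)/\log\log(1/\eps))$. Place
$\lfloor\eps_D/\eps\rfloor$ translates of $\psi(\Gamma)$ in disjoint discs.
A weak $\eps$-net for their union contains, in each disc, a weak
$\eps_D$-net for the corresponding translate. Thus
$f_2(\eps)\ge m/(48\eps)$, which proves the first assertion.

For the second, we use the standard inequality $\HD_d(p,q)\ge f_d(q/p)$
(see \cite{KST18,Keller26}). It holds because, among any $p$ convex sets
that each contain a $q/p$ fraction of a point multiset, some $q$ share a
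point by averaging. If $3\le q\le c(\log p/\log\log p)^2$ and $p$ is large,
then, for an absolute constant $c'>0$,
\[
 \HD_2(p,q)\ge c'\,\frac pq\Bigl(\frac{\log p}{\log\log p}\Bigr)^2
 \ge\frac{c'}c\,p.
\]
Any $c<c'$ completes the proof.
\end{proof}

\end{document}
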